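# Uniqueness of translating vortex patch pairs, from point vortices to the Sadovskii vortex

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the mirror-symmetric, steadily translating pairs of vortex patches of the two-dimensional Euler equations. Up to scaling and translation they form a single continuous curve. It starts at a pair of point vortices and ends at a pair of patches that touch along a segment, with right-angle corners. In particular, the Sadovskii vortex patch is unique. Every member of the family is nondegenerate, is the unique energy maximizer for its area and impulse, and is orbitally stable under odd, sign-preserving perturbations. The main step is to prove that every translating patch has Morse index one. The proof uses no computer assistance.

## 1. Introduction

Let $H=\{z=(x,y):y>0\}$. We call $\{y=0\}$ the *wall*. Set
$$
G(z,z')=\frac1{2\pi}\log\frac{|z-\bar z'|}{|z-z'|},\qquad G\omega=\int_HG(\cdot,z')\,\omega(z')\,dz'.
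$$
The energy and impulse of $\omega$ are $E(\omega)=\frac12\int_H\omega\,G\omega$ and $I(\omega)=\int_Hy\,\omega$.

**Definition.** A *translating patch* is a nonempty bounded open set $D\subset H$ such that, for some $W,\gamma\in\mathbb R$,
$$
u:=G1_D-Wy-\gamma=0\quad\text{on }\partial D. \tag{1.1}
$$

The odd extension of $1_D$ is then a counter-rotating pair that solves the Euler equations and travels with speed $W$. For a Jordan domain with piecewise $C^1$ boundary, (1.1) says exactly that the relative velocity is tangent to $\partial D$. We assume no regularity, connectedness, symmetry in $x$, or variational property. The dilation $D\mapsto\lambda D$ changes $(W,\gamma)$ into $(\lambda W,\lambda^2\gamma)$.

### Previous results

The computations of Deem–Zabusky [DZ] and Pierrehumbert [P] led to the conjecture that a curve of translating patches joins the point vortex pair to a touching pair, the *Sadovskii patch* [S, ST].

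Hmidi and Mateu [HM] constructed the curve near point vortices. Cao, Qin, Zhan and Zou [CQZZ] proved uniqueness and stability for concentrated pairs. García and Haziot [GH] continued the local curve until either the patches touch or the angular fluid velocity on their boundary degenerates. Whether the branch reaches a touching pair is listed as open in [QZ].

At the other end, Sadovskii patches were constructed by Choi–Jeong–Sim [CJS] and Huang–Tong [HT1], and again in [ACJSW, HT2]. Del Pino, Musso and Wei [dPMW] gave a computer-assisted proof of nondegeneracy for the Sadovskii patches in an explicit narrow band. Qin, Sim and Woo [QSW] proved that energy-maximizing Sadovskii patches are convex. It was not known whether these constructions give the same object, and uniqueness is stated as a central open question in [QSW, §1.5]. Away from the concentrated regime, the stability theorems [BNL, B, ACJSW] concern sets of maximizers.

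### New results

**Theorem A (classification).** *There are $M_*\in(0,\infty)$ and translating patches $D_M$, $0<M\le M_*$, of impulse $1$ and area $M$, with the following properties.*

1. *Every translating patch is obtained from exactly one $D_M$ by a dilation and a horizontal translation.*
2. *Each $D_M$ has the form $\{|x|<b(y),\ y_-<y<y_+\}$ with $b>0$, and $\nabla u\ne0$ on $\partial D_M\cap H$. If $M<M_*$, then $\gamma>0$ and $y_->0$. If $M=M_*$, then $\gamma=0$, $y_-=0$, $b(0+)>0$ and $b'(0+)=0$.*
3. *The map $M\mapsto\overline{D_M}$ is continuous on $(0,M_*]$, in $L^1$ and in the Hausdorff distance. For small $M$ it is the Hmidi–Mateu branch, up to scaling.*
4. *The map $M\mapsto\gamma/W^2$ is a decreasing homeomorphism from $(0,M_*]$ onto $[0,\infty)$. Hence for each $W>0$ and $\gamma\ge0$ there is exactly one translating patch, up to horizontal translation.*

Thus the conjectured curve exists, no singularity occurs on it before contact, and (1.1) has no other solutions. All the Sadovskii patches cited above coincide up to scaling and translation.

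For $0<M\le\infty$ let $\mathcal A_M=\{0\le\omega\le1:\ I(\omega)\le1,\ \int_H\omega\le M\}$. Write $\|f\|_*=\int_H(1+y)|f|$.

**Theorem B (maximality and stability).** *The maximizers of $E$ on $\mathcal A_M$ are exactly the horizontal translates of the indicator of $D_{\min(M,M_*)}$.*

*Moreover, for every translating patch $D$ and every $\varepsilon>0$ there is $\delta>0$ with the following property. If $\omega_0$ has bounded support, $0\le\omega_0\le1+\delta$ in $H$, and $\|\omega_0-1_D\|_*<\delta$, then the Yudovich solution starting from the odd extension of $\omega_0$ satisfies*
$$
\inf_{a\in\mathbb R}\|\omega(t)-1_{D+(a,0)}\|_*<\varepsilon\qquad\text{for all }t.
$$

Both theorems rest on a linear result. Let $\Gamma=\partial D\cap H$ and let $\nu$ be the measure $ds/|\nabla u|$ on $\Gamma$. Let $\mathcal H$ be the completion of $C_c^\infty(H)$ in the norm $\|\nabla\phi\|_2$.

**Theorem C (index and nondegeneracy).** *For every translating patch, the form*
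$$
\mathcal Q(\phi)=\int_H|\nabla\phi|^2-\int_\Gamma\phi^2\,d\nu
$$
*on $\mathcal H$ has Morse index one, and its kernel is spanned by $u_x$.*

The counter-rotating curve of [GH] lies on our family, which is therefore its maximal continuation. The setting of [GH] also requires each patch to be a polar graph about its conformal center. We neither use nor prove that property. We do not treat corotating pairs.

### Method

Section 2 determines the shape of an arbitrary translating patch. Section 3 builds coordinates from two symmetries: horizontal translation, and dilation about a suitable point. In these coordinates $\mathcal Q$ dominates a Neumann form on a cylinder, whose index we bound in Section 4. Section 5 deduces that all solutions are strict local maximizers on a compact convex set. A mountain pass argument then leaves room for only one.

Several ingredients have known sources. Lemma 2.2 is an infinitesimal Steiner symmetrization in the spirit of [GPSY]. Nodal arguments with symmetry fields are classical; see, for example, [L]. The potentials in Section 3 are given by Lelieuvre's formulas from surface theory. The quotient $G1_D/y$ is used as in [HT1], the iteration in Section 5 is of the type introduced in [ET], and the stability argument follows [BNL, B].

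## 2. The shape of a translating patch

In Sections 2–4, $D$ is an arbitrary translating patch. Put $\psi=G1_D$, $r=|z|$ and $U(x)=u_y(x,0)$. The odd extension of $\psi$ lies in $W^{2,p}_{\rm loc}(\mathbb R^2)$ for all $p<\infty$. It is harmonic near infinity, where $\nabla\psi=O(r^{-2})$.

**Lemma 2.1.** *We have $W>0$, $\max U>W$, $\gamma\ge0$ and $D=\{z\in H:u>0\}$.*

*Proof.* Let $V=\psi_y(\cdot,0)=U+W$. Then $V>0$ and $\int_{\mathbb R}V=|D|$. Integrating on vertical segments gives $\int_Du_y=0$. Therefore
$$
W|D|=\int_D\psi_y=-\int_H\psi_y\Delta\psi=\frac12\int_{\mathbb R}V^2. \tag{2.1}
$$
So $W>0$ and $\int V(V-2W)=0$. Since $V\to0$ at infinity, $\max V>2W$.

If $\gamma<0$, then $\overline D$ misses the wall. The maximum principle gives $\psi-Wy\le0$ in $H\setminus\overline D$, so $V\le W$, a contradiction. Hence $\gamma\ge0$. The maximum principle now gives $u>0$ in $D$ and $u\le0$ elsewhere. ∎

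We call $\{x=0,\ y>0\}$ the *axis*, and write $H^+=\{x>0,\ y>0\}$ and $e=-u_x$.

**Lemma 2.2.** *After a horizontal translation, $u$ is even in $x$ and $e>0$ in $H^+$. On $[0,\infty)$ the function $U$ decreases strictly from $U_0:=U(0)>W$ to $-W$.*

*Proof.* For $z\in D$, let $c(z)$ be the abscissa of the midpoint of the maximal horizontal segment in $D$ through $z$. By (1.1), $\psi_x$ has integral zero on each such segment. As $G_x$ is antisymmetric and integrable on $D\times D$,
$$
0=\int_Dc\,\psi_x=\frac12\iint_{D\times D}\big(c(z)-c(z')\big)G_x(z,z')\,dz\,dz'.
$$
Take two such segments $J,J'$ at different heights, with midpoints $c,c'$. The function $x\mapsto\int_{J'}G\,dx'$ is a strictly decreasing function of $|x-c'|$. Hence $(c-c')\int_J\int_{J'}G_x<0$ unless $c=c'$. So $c(z)$ is a.e. constant, and we translate to make it zero.

Up to a null set, then, $D=\{|x|<b(y)\}$ for some $b\ge0$. It follows that
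$$
e(z)=\int_0^\infty\big[G(z,(b(s),s))-G(z,(-b(s),s))\big]\,ds>0\quad\text{in }H^+. \tag{2.2}
$$
The same computation with the Poisson kernel shows that $U$ is strictly decreasing in $|x|$. ∎

We keep this normalization and denote by $x_0$ the positive zero of $U$.

A *Jacobi field* is a solution of $-\Delta f=f\nu$ that belongs to $W^{1,p}_{\rm loc}(\overline H)$ for all $p<\infty$. Wherever $\nabla u\ne0$ we have $\nabla1_D=(\nabla u)\,\nu$. Differentiating $-\Delta u=1_D$ therefore shows that
$$
e,\qquad u_y,\qquad Z=z\cdot\nabla u-2u,\qquad R_c=xu_y+(y-c)e\quad(c\in\mathbb R)
$$
are Jacobi fields in $H^+$. In particular $e$ is positive and superharmonic there. Hopf's lemma gives
$$
\liminf_{x\downarrow0}\frac{e(x,y)}x>0\quad(y>0),\qquad \liminf_{z\to(x_0,0)}\frac{e(z)}y>0. \tag{2.3}
$$

**Lemma 2.3.** *There are no $c\in\mathbb R$ and $0<y_1<y_2$ such that $R_c(x,y_1)<0<R_c(x,y_2)$ for all small $x>0$.*

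*Proof.* Write $R=R_c$. We first show that no bounded component $O$ of $\{R\ne0\}\cap H^+$ has $R=0$ on all of $\partial O$.

Suppose that one does, and let $g_\varepsilon=(|R|-\varepsilon)_+1_O$. Test the equation of $R$ with $g_\varepsilon$ and that of $e$ with $g_\varepsilon^2/e$. This gives
$$
\int|\nabla g_\varepsilon|^2=\int|R|g_\varepsilon\,d\nu,\qquad
\int e^2\Big|\nabla\frac{g_\varepsilon}e\Big|^2=\int|\nabla g_\varepsilon|^2-\int g_\varepsilon^2\,d\nu=\varepsilon\int g_\varepsilon\,d\nu.
$$
The first identity shows that $\int_OR^2\,d\nu<\infty$. Since $\varepsilon g_\varepsilon\le R^2$, the last term tends to zero with $\varepsilon$. Thus $R/e$ is a nonzero constant in $O$. This is impossible, because $\partial O$ meets $H^+$, where $e>0$.

Now $R=0$ on the axis, $R=xU(x)$ on the wall, and $R/x\to-W$ at infinity. So every positive component reaches the wall in $(0,x_0)$, and every negative component reaches it in $(x_0,\infty)$. If the lemma failed, an arc in $\{R>0\}$ would join $(0,y_2)$ to the first interval, and an arc in $\{R<0\}$ would join $(0,y_1)$ to the second. These arcs would have to cross. ∎

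**Lemma 2.4.** *The function $u$ has exactly one critical point $(0,y_c)$ in $H$, namely its maximum point. On the axis, away from $\Gamma$,*
$$
2u\,u_{yy}-u_y^2<0. \tag{2.4}
$$

*Proof.* All critical points lie on the axis. If two had heights $y_1<y_2$, then (2.3) would contradict Lemma 2.3 for $c\in(y_1,y_2)$. So there is only one. On the axis, $u_y>0$ below it and $u_y<0$ above it. In particular, $D$ meets the axis in an interval $(y_-,y_+)$.

Let $\sigma(y)=-u_{xx}(0,y)$ for $y\ne y_\pm$. It is positive by (2.3). Outside $\overline D$ we have $u<0<\sigma=u_{yy}$, so (2.4) holds there.

Inside $D$ we have $u_{yy}=\sigma-1$ and
$$
\lim_{x\downarrow0}R_c/x=\sigma\,(m-c),\qquad m:=y+u_y/\sigma.
$$
By Lemma 2.3, $m$ is nonincreasing. The inequality $m'\le0$ reads
$$
u_y\,\sigma'\ge\sigma(2\sigma-1).
$$
Thus $\sigma(y_c)\le\frac12$. If $\sigma>\frac12$ somewhere, the same inequality shows that $\sigma$ increases as we move from there toward $y_c$, which is impossible. Hence $u_{yy}\le-\frac12$ on $(y_-,y_+)$, and (2.4) follows. ∎

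Consequently $\Gamma=\{u=0\}\cap H$ is a $C^1$ curve on which $\nabla u\ne0$, and the fields above are Jacobi fields in all of $H$. Also
$$
D=\{|x|<b(y),\ y_-<y<y_+\}.
$$
Since $U_0>0$, we have $y_-=0$ exactly when $\gamma=0$.

**Lemma 2.5.** *If $\gamma=0$, then $b(0+)=x_0$, $b'(0+)=0$, and $e/y\to\infty$ as $z\to(x_0,0)$.*

*Proof.* The function $v=u/y$ is continuous on $\overline H$ and equals $U$ on the wall. So $b(0+)=x_0$.

For fixed $z$, the kernel $\partial_y(G(z,z')/y)$ is $O(|z-z'|^{-1})$ near $z$ and $O(|z'|^{-3})$ at infinity. By scaling and translation, its $L^1(dz')$ norm is independent of $z$. Thus $|v_y|\le C$, and $|b'|=|v_y/v_x|\le Cy/e$. By (2.3), $|b(s)-x_0|\le Cs$ for small $s$. Fatou's lemma in (2.2) now gives
$$
\liminf_{z\to(x_0,0)}\frac ey\ge\frac1\pi\int_0^{y_+}\Big[\frac s{(x_0-b(s))^2+s^2}-\frac s{(x_0+b(s))^2+s^2}\Big]ds=\infty.
$$
Hence $b'\to0$. ∎

By Hardy's inequality,
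$$
\int_0^\infty\sup_x\phi(x,y)^2\,\frac{dy}y\le2\|\phi/y\|_2\|\phi_x\|_2\le4\|\nabla\phi\|_2^2\qquad(\phi\in\mathcal H). \tag{2.5}
$$
Near the corners $(\pm x_0,0)$ of a touching patch, $d\nu=dy/|e|=o(1)\,dy/y$. Combining this with the usual trace theorem, we see that in all cases the trace map
$$
\iota:\mathcal H\to L^2(\nu)\quad\text{is compact.} \tag{2.6}
$$

## 3. A hodograph transformation

Write $*dg=-g_y\,dx+g_x\,dy$. If $f,g$ are Jacobi fields, the form $f*dg-g*df$ is closed. Let $[f,g]\in W^{1,p}_{\rm loc}(\overline H)$ be its primitive vanishing at the origin. Define
$$
\beta=\frac{4\gamma}{U_0-W},\qquad k=\beta u_y-Z,\qquad K=[k,e],\qquad P=[u_y,e],\qquad X=[k,u_y].
$$
The field $-k$ is generated by dilation about $(0,\beta)$. The functions $k,K,P$ are even in $x$, and $X$ is odd.

Since $d[f,e]=-e^2*d(f/e)$, we have $\operatorname{div}(e^{-2}\nabla[f,e])=0$ in $H^+$. So every linear combination of $K$ and $P$ satisfies the strong maximum principle in $H^+$. We now compute their boundary values.

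**On the wall.** Here $e=0$, $Z=2\gamma$ and $d[f,e]=f\,dU$, except possibly at $\pm x_0$. By continuity and the choice of $\beta$,
$$
P=\tfrac12(U-U_0)(U+U_0),\qquad K=\tfrac\beta2(U-U_0)(U+W)\le0,\qquad k(0,0)=\tfrac\beta2(U_0+W). \tag{3.1}
$$

**At infinity.** In polar coordinates $(r,\alpha)$ we have $\psi=d\,r^{-1}\sin\alpha+O(r^{-3})$ with $d=I(1_D)/\pi$. This expansion may be differentiated. Thus $e=d\,r^{-2}\sin2\alpha+O(r^{-4})$ and $k=-Wy+\text{const}+O(r^{-1})$. Integrating $K_\alpha=r(ke_r-ek_r)$ from the wall gives
$$
K=2Wd\,r^{-1}\sin^3\alpha+O(r^{-2}). \tag{3.2}
$$
Also $\nabla P=O(r^{-3})$, so $P$ has a limit at infinity.

**On the axis.** Away from $\Gamma$, we have $d[f,e]=f\sigma\,dy$ with $\sigma>0$, and (2.4) gives
$$
k\,u_{yy}-u_y\,k_y=2u\,u_{yy}-u_y^2<0. \tag{3.3}
$$
So $k/u_y$ increases strictly on $(0,y_c)$ and on $(y_c,\infty)$. We also have $k(0,0)\ge0$, $k(0,y_c)=2u(0,y_c)>0$ and $k(0,y)\to-\infty$. Therefore $k$ has exactly one zero $A$ on the axis. It is positive on the *lower arc* below $A$ and negative on the *upper arc* above $A$.

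It follows that $K$ increases from $0$ to $\kappa:=K(A)$ along the lower arc, and decreases back to $0$ along the upper arc. By the maximum principle, $K<\kappa$ in $H\setminus\{A\}$. On each arc $dP/dK=u_y/k$, which decreases strictly in $y$ by (3.3). Hence
$$
P\text{ is strictly concave in }K\text{ on the lower arc, and strictly convex in }K\text{ on the upper arc.} \tag{3.4}
$$

In $H\setminus\{A\}$ we can write
$$
k=\rho\cos\vartheta,\qquad e=\rho\sin\vartheta,\qquad\rho>0,\quad\vartheta\in\mathbb T=\mathbb R/2\pi\mathbb Z.
$$
Then
$$
dK=\rho^2*d\vartheta. \tag{3.5}
$$

**Lemma 3.1.** *The map $(\vartheta,K)$ is a locally quasiconformal homeomorphism from $\Omega=\{0<K<\kappa\}$ onto the cylinder $\mathcal C=\mathbb T\times(0,\kappa)$.*

*Proof.* By (3.5) the map is locally quasiregular. By (3.1) and (3.2), the sets $\{t_1\le K\le t_2\}$ with $0<t_1<t_2<\kappa$ are compact in $\Omega$. So the map is proper, and hence nonconstant on each component of $\Omega$.

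By Stoïlow's factorization [AIM, Chapter 5], each component is a finite branched covering of $\mathcal C$ with a discrete set of branch values. Every point with $\vartheta=0$ has exactly one preimage, on the lower arc. So there is one component, and the degree is one. ∎

Such a change of variables preserves $W^{1,2}_{\rm loc}$, and the chain rule and area formula hold for it [AIM, Chapter 3]. From now on we use $(\vartheta,K)$ as coordinates on $\Omega$. Put
$$
a=\rho^4,\qquad\eta=u_y/\rho.
$$

**Lemma 3.2.** *For each $t\in(0,\kappa)$ there is a positive $\Phi\in C^1\cap W^{2,2}_{\rm loc}$ on $\mathbb T\times(t,\kappa)$ such that*
$$
a\Phi_{KK}+\Phi_{\vartheta\vartheta}+\Phi=0,\qquad\Phi_{KK}=\eta_K. \tag{3.6}
$$

*Proof.* Let $A_t$ be the point of the lower arc where $K=t$.

*Step 1: $P\le P(A_t)$ on $\{K=t\}$.* Let $\mu=(u_y/k)(A_t)$ and $L=P-\mu K$. By (3.4), the maximum of $L$ on the closed lower arc is $L(A_t)$, which is positive. On the wall,
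$$
L=\tfrac12(U-U_0)\big[U+U_0-\mu\beta(U+W)\big].
$$
The bracket is affine in $U\in[-W,U_0]$. At $U=-W$ it equals $U_0-W>0$. At $U=U_0$ it equals $2(u_y-\mu k)(0,0)$. This is nonnegative, because $u_y/k>\mu$ below $A_t$.

So $L\le0$ on the wall and at infinity. By convexity, $L\le L(A_t)$ on the upper arc as well. The maximum principle gives $L\le L(A_t)$ in $H$, which proves the claim.

*Step 2: definition of $\Phi$.* Let $Y=P-P(A_t)-c(K-t)$, with $c$ chosen so that $Y(A)=0$. Set
$$
\Phi=Y\cos\vartheta+X\sin\vartheta.
$$
With $h=u_y-ck$ we have $dY=h*de-e*dh$ and $dX=k*dh-h*dk$. Therefore
$$
\cos\vartheta\,dY+\sin\vartheta\,dX=(h/\rho)\,dK,\qquad
\cos\vartheta\,dX-\sin\vartheta\,dY=\rho^2*d(h/\rho).
$$
The first identity gives
$$
\Phi_K=h/\rho=\eta-c\cos\vartheta,\qquad\Phi_\vartheta=X\cos\vartheta-Y\sin\vartheta.
$$
Both are continuous and in $W^{1,2}_{\rm loc}(\mathcal C)$. Since $*dK=-\rho^2d\vartheta$ and $*d\vartheta=\rho^{-2}dK$, the second identity gives $\Phi_{\vartheta\vartheta}=-\rho^4(h/\rho)_K-\Phi$. This proves (3.6).

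*Step 3: positivity.* By Step 1, $Y\le0$ on $\{K=t\}$. Together with (3.4), this shows that for $t<K<\kappa$ we have $Y>0$ on the lower arc and $Y<0$ on the upper arc. So $\Phi>0$ at $\vartheta=0,\pi$. Also $\Phi_\vartheta=0$ there, because $X$ is odd.

Since $\Phi$ is even in $\vartheta$, consider $g=\Phi/\sin\vartheta$ on the rectangle $(0,\pi)\times(t,\kappa)$. We check that $\liminf g\ge0$ at every boundary point.

- At the sides $\vartheta=0,\pi$ with $t\le K<\kappa$, this follows from $\Phi\ge0$, $\Phi_\vartheta=0$ and $\Phi\in C^1(\mathcal C)$.
- On $K=t$ we have $g_\vartheta=-Y/\sin^2\vartheta\ge0$. Also $g(0+,t)=0$, since $X(A_t)=Y(A_t)=0$.
- As $K\to\kappa$, the level sets shrink to $A$, where $X=Y=0$. So $\Phi_\vartheta\to0$ uniformly. Integrating from the nearer side gives $\Phi\ge-o(1)\sin\vartheta$.

If $g$ were negative somewhere, it would attain a minimum $-m<0$ in the interior. Then $\Phi+m\sin\vartheta$ would be a nonnegative solution of the first equation in (3.6) with an interior zero. The strong maximum principle for $W^{2,2}_{\rm loc}$ solutions [GT, Theorem 9.6] would make it vanish identically. This contradicts $\Phi>0$ on the sides.

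So $\Phi\ge0$ on $\mathbb T\times(t,\kappa)$, and the same principle gives $\Phi>0$. ∎

The next lemma supplies the strictness needed for nondegeneracy.

**Lemma 3.3.** *There is a closed coordinate rectangle $\mathcal R\subset\Omega\setminus\overline D$ near which $(\vartheta,K)$ is a smooth diffeomorphism and $\eta_K>0$.*

*Proof.* Outside $\overline D$, consider
$$
\mathcal D=\det\begin{pmatrix}k&e&u_y\\k_x&e_x&u_{xy}\\k_y&e_y&u_{yy}\end{pmatrix}
=\rho^3(\vartheta_x\eta_y-\vartheta_y\eta_x).
$$
The expansions at infinity give
$$
\mathcal D=-W^2e_x+O(r^{-5})=2W^2d\,r^{-3}\sin3\alpha+O(r^{-5}).
$$
Far out on the ray $\alpha=\pi/6$ we thus have $\mathcal D>0$, and $K>0$ by (3.2). At such a point $\nabla\vartheta\ne0$. By (3.5) the coordinates are smooth there, and $\mathcal D=\rho^5|\nabla\vartheta|^2\eta_K$. ∎

## 4. Morse index and nondegeneracy

**Lemma 4.1.** *Let $C=\mathbb T\times(t_1,t_2)$, and let $\tilde a$ be measurable and bounded between positive constants. Suppose that $\Phi\in W^{2,2}(C)$ is positive on $\overline C$ and satisfies $\tilde a\Phi_{KK}+\Phi_{\vartheta\vartheta}+\Phi\le0$. Then*
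$$
\int_C\big(\tilde a\,w_K^2+w_\vartheta^2-w^2\big)\ge0\qquad\text{for all }w\in H^1(C)\text{ with }\int_Cw=0.
$$

*Proof.* Otherwise $-\partial_K(\tilde a\,\partial_K)-\partial_\vartheta^2$ has a Neumann eigenfunction $w$ with eigenvalue $\lambda\in(0,1)$. Set $\Psi=\int_{t_1}^Kw\,dK'$. Testing with $\int_K^{t_2}\chi\,dK'$, for $\chi\in C_c^\infty(C)$, gives
$$
\tilde a\Psi_{KK}+\Psi_{\vartheta\vartheta}+\lambda\Psi=0.
$$
In particular $\Psi\in W^{2,2}(C)$, so $\Psi$ is continuous on $\overline C$.

Testing with functions of $\vartheta$ alone shows that $\Psi(\cdot,t_2)$ solves $g''+\lambda g=0$ on $\mathbb T$. Since $0<\lambda<1$, it vanishes. Thus $\Psi=0$ at both ends of $C$.

Multiply $\Psi$ by a constant so that $\max\Psi/\Phi=1$. Then $\Phi-\Psi$ is nonnegative, has an interior zero, and satisfies
$$
(\tilde a\,\partial_K^2+\partial_\vartheta^2)(\Phi-\Psi)\le-\Phi+\lambda\Psi\le0.
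$$
The strong maximum principle gives $\Phi=\Psi$, which is false at the ends. ∎

**Proof of Theorem C.** *Step 1: reduction to the cylinder.* The space $C_c^\infty(H\setminus\{A\})$ is dense in $\mathcal H$. Take $\phi$ in this space and put $w=\phi/\rho$. Test the equations of $k$ and $e$ with $kw^2$ and $ew^2$, and add. This gives
$$
\mathcal Q(\phi)=\int_H\rho^2\big(|\nabla w|^2-w^2|\nabla\vartheta|^2\big).
$$

The set $\{K\le0\}$ misses the axis, and on it
$$
|\nabla w|^2-w^2|\nabla\vartheta|^2=|\nabla w-w\cot\vartheta\,\nabla\vartheta|^2+\nabla\vartheta\cdot\nabla(w^2\cot\vartheta).
$$
By (3.5), the field $1_{\{K\le0\}}\rho^2\nabla\vartheta$ is the rotated gradient of $\min(K,0)$. It is therefore divergence free, and it vanishes near the axis. So the last term contributes zero, and the integral over $\{K\le0\}$ is nonnegative.

Changing variables in $\Omega$, with Jacobian $\rho^2|\nabla\vartheta|^2$, we obtain
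$$
\mathcal Q(\phi)-\mathcal Q_0(\phi)\ge\int_{\mathcal C}\big(\tilde a\,w_K^2+w_\vartheta^2-w^2\big)\,d\vartheta\,dK. \tag{4.1}
$$
Here $\tilde a=a/2$ on $\mathcal R$, $\tilde a=a$ elsewhere, and
$$
\mathcal Q_0(\phi)=\frac12\int_{\mathcal R}a\,w_K^2\,d\vartheta\,dK.
$$
Each term in (4.1) is integrable. The form $\mathcal Q_0$ is nonnegative and extends continuously to $\mathcal H$.

*Step 2: $\mathcal Q-\mathcal Q_0$ is not negative definite on any two-dimensional space.* If it were, we could take that space inside $C_c^\infty(H\setminus\{A\})$. The right side of (4.1) would remain negative definite after restriction to some $C=\mathbb T\times(t_1,t_2)$ with $0<t_1<t_2<\kappa$.

Take $\Phi$ from Lemma 3.2 with $t<t_1$. Since $\Phi_{KK}>0$ on $\mathcal R$, it satisfies the hypothesis of Lemma 4.1. But some nonzero element of our space has $\int_Cw=0$. This contradicts that lemma.

*Step 3: counting.* By (2.6), $\iota^*\iota$ is compact. Let $\mathcal V\subset\mathcal H$ be the sum of its eigenspaces with eigenvalue at least $1$. Then $\mathcal Q\le0$ on $\mathcal V$, and the elements of $\mathcal V$ are harmonic in the connected set $H\setminus\overline D$. The field $e$ lies in $\mathcal V$, with eigenvalue $1$.

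Suppose that $\phi\in\mathcal V$ and $\mathcal Q_0(\phi)=0$. On $\mathcal R$ we then have $\phi=\rho\,w(\vartheta)$ and
$$
0=\Delta\phi=\rho|\nabla\vartheta|^2(w''+w).
$$
So $\phi=c_1e+c_2k$ on $\mathcal R$, and hence throughout $H\setminus\overline D$. Since $\nabla k$ is not square integrable at infinity, $c_2=0$. Thus $\phi-c_1e\in\mathcal V$ has zero trace on $\Gamma$. As $\mathcal Q\le0$ on $\mathcal V$, we get $\phi=c_1e$.

Hence $\mathcal Q-\mathcal Q_0$ is negative definite on any complement of $\mathbb Re$ in $\mathcal V$. By Step 2, $\dim\mathcal V\le2$.

*Step 4: a negative direction.* The operators $\iota^*\iota$ and $\iota\iota^*$ have the same nonzero eigenvalues, with multiplicity. On $L^2(\nu)$ put
$$
q(f,g)=\int(f-\iota\iota^*f)\,g\,d\nu,\qquad\text{and let}\quad\ell=Wy+2\gamma.
$$
Both $\ell$ and $Z$ lie in $L^2(\nu)$, by Lemma 2.5 and the bound $|Z|\le C|\nabla u|$ on $\Gamma$. The function $Z-\ell=z\cdot\nabla\psi-2\psi$ belongs to $\mathcal H$ and satisfies $-\Delta(Z-\ell)=Z\nu$. So it equals $\iota^*Z$. Since $Z\,d\nu=-z\cdot n\,ds$, with $n$ the outer normal,
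$$
q(Z,g)=\int\ell g\,d\nu,\qquad q(Z,Z)=-\int_D(3Wy+4\gamma)<0. \tag{4.2}
$$
So there is an eigenvalue greater than $1$. Together with $\dim\mathcal V\le2$, this proves the theorem. ∎

We will use Theorem C in the following form.

**Corollary 4.2.** *If $\phi\in\mathcal H$ is nonzero and even in $x$, then*
$$
\min_{s\in\mathbb R}\int(\phi+s\ell)^2\,d\nu<\int_H|\nabla\phi|^2.
$$

*Proof.* Let $f=\phi+s\ell$ realize the minimum, so that $f\perp\ell$ in $L^2(\nu)$. If the inequality fails, then $f\ne0$ and
$$
\|f\|^2_{L^2(\nu)}=\int f\phi\,d\nu\le\|\iota^*f\|_{\mathcal H}\|\phi\|_{\mathcal H}\le\|\iota^*f\|_{\mathcal H}\|f\|_{L^2(\nu)}.
$$
Thus $q(f,f)\le0$. By (4.2), $q(Z,f)=0$ and $q(Z,Z)<0$. The even functions $f,Z$ and the odd function $e$ therefore span a three-dimensional space on which $q\le0$. This contradicts $\dim\mathcal V\le2$. ∎

## 5. From the linear theorem to uniqueness

Fix $M\in(0,\infty]$. Call a function *Steiner symmetric* if it is even in $x$ and nonincreasing in $|x|$. Let $\mathcal S_M$ be the set of Steiner symmetric elements of $\mathcal A_M$. With the weak-$*$ topology of $L^\infty$, it is compact, convex and metrizable.

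**Lemma 5.1.** *The maps $\omega\mapsto G\omega$ and $\omega\mapsto G\omega/y$ are continuous from $\mathcal S_M$ to the space of continuous functions on $\overline H$ that vanish at infinity. Consequently $\int\omega'G\omega$ is jointly continuous on $\mathcal S_M\times\mathcal S_M$.*

*Proof.* We have
$$
G\le\frac1{2\pi}\log\Big(1+\frac{2\min(y,y')}{|z-z'|}\Big)\le\frac{\min(y,y')}{\pi|z-z'|},\qquad G\le\frac{yy'}{\pi|z-z'|^2}.
$$
For $\omega\in\mathcal A_\infty$ and $m=\int_{B_R(z)}\omega$, splitting the integral at $|z-z'|=R$ gives
$$
\frac{G\omega(z)}y\le C\sqrt m+\frac1{\pi R^2},\qquad G\omega(z)\le C_R\log(2+y)\sqrt m+\frac1{\pi R}. \tag{5.1}
$$

If $\omega\in\mathcal S_M$, then $m\le C_R|z|^{-1/2}$ for large $|z|$. When $y\ge|z|/2$, this follows from $I(\omega)\le1$. When $|x|\ge|z|/2$, monotonicity gives $\int_{B_R(z)}y'\omega\le C_R/|x|$. Hence $m\le2R\tau+C_R/(\tau|x|)$ for every $\tau>0$, and we take $\tau=|x|^{-1/2}$.

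So $G\omega$ and $G\omega/y$ decay at infinity, uniformly on $\mathcal S_M$. They are also jointly continuous in $(\omega,z)$. Indeed, $z\mapsto G(z,\cdot)/y$ is continuous from $\overline H$ to $L^1_{\rm loc}(\overline H)$, and the tails are uniformly small. The last assertion follows by writing $\int\omega'G\omega=\int(y\omega')(G\omega/y)$. ∎

In particular all energies are finite. By truncation, if $\delta$ is a difference of two elements of $\mathcal S_M$, then $G\delta\in\mathcal H$ and $2E(\delta)=\|\nabla G\delta\|_2^2$.

### The iteration

Given $\omega\in\mathcal S_M\setminus\{0\}$, maximize $\omega'\mapsto\int\omega'G\omega$ over $\mathcal S_M$. The two integral constraints hold strictly at $\omega'=0$. So there are Lagrange multipliers $W,\gamma\ge0$, with $\gamma=0$ if $M=\infty$, with the following properties:

- Each maximizer saturates every constraint whose multiplier is positive.
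- Each maximizer also maximizes $\int(G\omega-Wy-\gamma)\,\omega'$ among Steiner symmetric $0\le\omega'\le1$ for which the constrained integrals are finite.

By the computation in (2.2) and the layer-cake formula, $G\omega$ is strictly decreasing in $|x|$. So the set $\{G\omega=Wy+\gamma\}$ is null. The maximizer is therefore unique and equals
$$
\mathcal N\omega:=1_{\{G\omega>Wy+\gamma\}}.
$$
The multipliers are not both zero, so this set is bounded by Lemma 5.1.

By uniqueness and compactness, $\mathcal N$ is a continuous map of $\mathcal S_M\setminus\{0\}$ into itself. Moreover
$$
E(\mathcal N\omega)-E(\omega)=\int(\mathcal N\omega-\omega)\,G\omega+E(\mathcal N\omega-\omega)>0\quad\text{unless }\mathcal N\omega=\omega. \tag{5.2}
$$

**Lemma 5.2.** *The fixed points of $\mathcal N$ are exactly the indicators of the centered translating patches of impulse $1$ such that either $\gamma>0$ and $|D|=M$, or $\gamma=0$ and $|D|\le M$.*

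*Proof.* A fixed point is the indicator of a translating patch. By Lemma 2.1, $W>0$, so the stated constraints hold.

Conversely, let $D$ be such a patch, and let $\delta=\omega-1_D$ with $\omega\in\mathcal S_M$. Then
$$
\int\delta\,G1_D=\int u\,\delta+W\int y\,\delta+\gamma\int\delta, \tag{5.3}
$$
where the last term is omitted if $\gamma=0$. Each term on the right is nonpositive, so $\mathcal N1_D=1_D$. ∎

**Proposition 5.3.** *Every fixed point of $\mathcal N$ is a strict local maximizer of $E$ on $\mathcal S_M$.*

*Proof.* Suppose that $\omega_n\to1_D$ in $\mathcal S_M$, with $\omega_n\ne1_D$ and $E(\omega_n)\ge E(1_D)$. Set
$$
\delta_n=\omega_n-1_D,\qquad\varepsilon_n=\sqrt{2E(\delta_n)}\to0,\qquad\phi_n=G\delta_n/\varepsilon_n.
$$
Then $\|\nabla\phi_n\|_2=1$. Along a subsequence $\phi_n\rightharpoonup\phi$ in $\mathcal H$, where $\phi$ is even and $\|\nabla\phi\|_2\le1$.

We have $0\le E(\omega_n)-E(1_D)=\int\delta_nG1_D+\varepsilon_n^2/2$. So each of the three terms on the right of (5.3) lies in $[-\varepsilon_n^2/2,0]$. Fix $s\in\mathbb R$ and put
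$$
f_n=\phi_n+s\ell,\qquad f=\phi+s\ell,\qquad u_n=u+\varepsilon_nf_n,\qquad S_n=|u_n|\,1_{\{u_n>0\}\triangle D}.
$$
Since $0\le\omega_n\le1$,
$$
\int S_n\ge\int u_n\delta_n=\int u\,\delta_n+\varepsilon_n^2+s\varepsilon_n\int\ell\,\delta_n\ge\tfrac12\varepsilon_n^2-O(\varepsilon_n^3). \tag{5.4}
$$
We claim that
$$
\liminf_{n\to\infty}\varepsilon_n^{-2}\int S_n\le\frac12\int f^2\,d\nu. \tag{5.5}
$$

The function $u/\ell$ is continuous on $\overline H$, vanishes only on $\overline\Gamma$, and stays away from zero at infinity. By Lemma 5.1, $\varepsilon_nf_n/\ell\to0$ uniformly. So the supports of $S_n$ shrink to $\overline\Gamma$.

Where $S_n\ne0$ we have $|u|+|u_n|=\varepsilon_n|f_n|$. Hence, on any horizontal segment $J$ where $u_x\ne0$,
$$
\varepsilon_n^{-2}\int_JS_n\,dx\le\frac{2\sup_Jf_n^2}{\inf_J|u_x|}. \tag{5.6}
$$

If $\gamma=0$, fix a large $\Lambda$. By Lemma 2.5, there are small squares at the two corners in which $|u_x|\ge\Lambda y$. By (5.6) and (2.5), these squares contribute at most $C/\Lambda$ to $\varepsilon_n^{-2}\int S_n$, with $C$ independent of $n$ and $\Lambda$.

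Cover the rest of $\overline\Gamma$ by finitely many rectangles, compactly contained in $H$, on each of which $|u_x|$ or $|u_y|$ is bounded below. Take a partition of unity near $\overline\Gamma$ subordinate to the whole cover. Consider a rectangle with cutoff $\chi$ on which $|u_x|$ is bounded below. The other case is the same with $x$ and $y$ exchanged.

Rellich's theorem and the inequality $\sup_xg^2\le C\int(g^2+|gg_x|)\,dx$ show that $\sup_x|f_n-f|\to0$ in $L^2(dy)$. Along a subsequence, this convergence holds for a.e. $y$ and has a majorant in $L^2(dy)$. For such $y$, rescale $x$ by $\varepsilon_n$ about the zero of $u(\cdot,y)$. This gives
$$
\varepsilon_n^{-2}\int\chi S_n\,dx\longrightarrow\frac{\chi f^2}{2|u_x|}\quad\text{evaluated at that zero},
$$
with limit $0$ if there is no zero. By (5.6), dominated convergence applies in $y$. Since $d\nu=dy/|u_x|$, the rectangle contributes $\frac12\int\chi f^2d\nu$ in the limit. Summing and letting $\Lambda\to\infty$ proves (5.5).

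By (5.4) and (5.5), $\int(\phi+s\ell)^2d\nu\ge1\ge\|\nabla\phi\|_2^2$ for every $s$. Taking $s=0$ shows that $\phi\ne0$. This contradicts Corollary 4.2. ∎

**Proposition 5.4.** *For each $M\in(0,\infty]$, the map $\mathcal N$ has exactly one fixed point. It is the unique maximizer of $E$ on $\mathcal S_M$.*

*Proof.* A maximizer exists by compactness, and every maximizer is a fixed point by (5.2).

Suppose that $\omega_0\ne\omega_1$ are fixed points. Let $c$ be the supremum of $\min_\Sigma E$ over all compact connected sets $\Sigma\subset\mathcal S_M$ containing both. The straight segment shows that $c>0$. These sets form a compact family in the Hausdorff metric, so some $\Sigma$ attains $c$.

Let $\omega\in\Sigma$. If $\omega$ is not a fixed point, then $E(\mathcal N\omega)>c$ by (5.2). If it is a fixed point, then it is a strict local maximizer and is not isolated in $\Sigma$. So again $E(\mathcal N\omega)=E(\omega)>c$.

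Thus $\mathcal N(\Sigma)$ is a compact connected set containing $\omega_0$ and $\omega_1$ on which $\min E>c$. This is a contradiction. ∎

## 6. Proofs of Theorems A and B

**Proof of Theorem A.** *Parts 1 and 2.* Apply Lemma 5.2 and Proposition 5.4 with $M=\infty$. They give exactly one centered translating patch with impulse $1$ and $\gamma=0$. Call its area $M_*$, and call the patch $D_{M_*}$.

This patch is also the fixed point for every $M\ge M_*$. So no patch with impulse $1$ and $\gamma>0$ has area at least $M_*$. For $M<M_*$, the unique fixed point must have $\gamma>0$, and hence area $M$. Call this patch $D_M$.

Every translating patch can be centered and rescaled to have impulse $1$, so part 1 follows. Part 2 was proved in Section 2.

*Part 3.* The function $\mathcal E(M)=\max_{\mathcal S_M}E$ is nondecreasing and satisfies $\mathcal E(\theta M)\ge\theta^2\mathcal E(M)$ for $0<\theta<1$. So it is continuous.

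Let $M_n\to M$ in $(0,M_*]$. Every weak-$*$ limit point of $1_{D_{M_n}}$ maximizes $E$ on $\mathcal S_M$, and so equals $1_{D_M}$. Since the areas converge, the convergence holds in $L^1$. Therefore $\psi_n$, $\psi_n/y$ and $\nabla\psi_n$ converge uniformly, and $W_n\to W$ by (2.1). The $\gamma_n$ are bounded, and any limit point $\gamma'$ satisfies $D_M=\{\psi>Wy+\gamma'\}$ up to a null set. Hence $\gamma_n\to\gamma$.

The sets $D_{M_n}\subset\{\psi_n/y>W_n\}$ are uniformly bounded, and they eventually contain any compact subset of $D_M$. Their limit points lie in $\{u\ge0\}\cap\{\psi/y\ge W\}=\overline{D_M}$. This proves Hausdorff convergence.

Hmidi and Mateu [HM] (see also [GH, §6]) construct translating patches $(0,d_0)+\varepsilon O_\varepsilon$ for small $\varepsilon>0$. Here $d_0$ is fixed, and the Jordan domains $O_\varepsilon$ depend continuously on $\varepsilon$ and converge in $C^1$ to the unit disc. After rescaling to impulse $1$, their areas vary continuously and tend to zero. By part 1, they are the patches $D_M$ for all small $M$.

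*Part 4.* The function $\gamma/W^2$ is continuous in $M$ and vanishes only at $M_*$. On the Hmidi–Mateu branch, $W\sim\varepsilon^2/(4d_0)$ and $\gamma\sim\frac12\varepsilon^2\log(1/\varepsilon)$. So $\gamma/W^2\to\infty$ as $M\to0$. It remains to show that it is locally injective on $(0,M_*)$.

Suppose that it is not, and rescale to $W=1$. We obtain distinct centered solutions $u_n,u_n'$ with the same $\gamma_n$, both converging in $C^1$ to a solution $u$ with $\gamma>0$. For a function $v$, let $\nu[v]=ds/|\nabla v|$ on $\{v=0\}$. Then
$$
1_{\{u_n'>0\}}-1_{\{u_n>0\}}=(u_n'-u_n)\,\nu_n,\qquad\nu_n=\int_0^1\nu\big[u_n+\tau(u_n'-u_n)\big]\,d\tau.
$$
The measures $\nu_n$ are supported in a fixed compact subset of $H$ and converge weakly to $\nu$. They give mass at most $Cr$ to every disc of radius $r$.

The functions $\phi_n=(u_n'-u_n)/\|u_n'-u_n\|_\infty$ satisfy $\phi_n=G(\phi_n\nu_n)$. So they are equicontinuous and decay uniformly. A subsequence converges uniformly to an even $\phi\ne0$ with $\phi=G(\phi\nu)$. This contradicts Theorem C. ∎

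**Proof of Theorem B.** By Riesz's rearrangement inequality on each pair of horizontal lines, Steiner symmetrization does not decrease $E$. The kernel $G$ is strictly decreasing in $|x-x'|$. So equality holds only if $\omega$ is a horizontal translate of its symmetrization [LL, Theorem 3.9]. The first assertion now follows from Proposition 5.4.

Next let $M\le M_*$, and let $\omega_n\in\mathcal A_M$ satisfy $E(\omega_n)\to\mathcal E(M)$. We show that, after horizontal translations, a subsequence converges to $1_{D_M}$ in $\|\cdot\|_*$.

Since $2E(\omega_n)\le\sup G\omega_n/y$, (5.1) provides discs of a fixed radius on which the mass of $\omega_n$ is bounded below. Their heights are bounded because $I(\omega_n)\le1$. After translating and passing to a subsequence, $\omega_n\to\omega\ne0$ weak-$*$.

Choose $R_n\to\infty$ so slowly that:

- the mass, impulse and energy of $\omega_n'=\omega_n1_{B_{R_n}}$ converge to those of $\omega$;
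- the mass of $\omega_n$ in $B_{2R_n}\setminus B_{R_n}$ tends to zero.

Put $\omega_n''=\omega_n-\omega_n'$. The first bound in (5.1), with $R=R_n$, gives $\int\omega_n'G\omega_n''\to0$. Hence
$$
\mathcal E(M)=E(\omega)+\lim E(\omega_n'').
$$

Suppose that the last limit is positive. By Lemma 5.1, the symmetrizations of $\omega_n''$ have a limit point $\omega''$ with at least that energy. The masses of $\omega$ and $\omega''$ sum to at most $M$, and their impulses sum to at most $1$.

Replace each of $\omega,\omega''$ by the maximizer for its own mass and impulse bounds. By the first assertion and scaling, these maximizers are bounded patches. Place them side by side without overlap. Their interaction energy is positive, so their sum is an element of $\mathcal A_M$ with energy greater than $\mathcal E(M)$. This is impossible.

So $\omega$ is a maximizer, and after a further translation $\omega=1_{D_M}$. As $D_M$ saturates both constraints,
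$$
\|\omega_n-1_{D_M}\|_*\le2(M+1)-2\int_{D_M}(1+y)\,\omega_n\longrightarrow0.
$$

Finally, by scaling it suffices to prove stability for $D=D_M$. If it failed, there would be solutions $\omega_n$ with $\delta_n\to0$, and times $t_n$, such that $\omega_n(t_n)$ is at distance at least $\varepsilon$ from every translate of $1_{D_M}$. The flow preserves the pointwise bounds, mass, impulse and energy in $H$. By (5.1), the initial energies converge to $\mathcal E(M)$. So, for suitable constants $\theta_n\to1$, the functions $\theta_n\omega_n(t_n)$ form a maximizing sequence in $\mathcal A_M$. This contradicts the compactness just proved. ∎
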